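\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\occ}{occ}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

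\begin{document}

\title[The Marchenko-Pastur law for an arbitrary last passage profile]{The Marchenko-Pastur law for last passage percolation with an arbitrary profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Robinson--Schensted--Knuth shape of a large matrix with independent geometric entries whose means follow an arbitrary integrable profile. For parameters of product form this shape is a determinantal ensemble, and its limits include the Marchenko-Pastur law and its $q$-deformation. We determine the limit for every profile. It is given by a variational problem whose integrand is the largest weight per site that a dense family of disjoint paths of prescribed slope can collect. We compute this surface tension in closed form at all slopes, by solving the many-path problem on a cylinder. As consequences, we obtain explicit limit laws for band matrices and an explicit variational formula for permutations sampled from any density. In particular, we prove Sj\"ostrand's conjecture that a uniform sample from a diamond has a triangular limit shape.
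\end{abstract}

\maketitle

\section{Introduction and main results}

The Marchenko-Pastur law \cite{MP67} describes two rather different objects. It is the limiting spectrum of a Wishart matrix. By the work of Johansson \cite{Jo00}, it is also the limit of the Robinson--Schensted--Knuth (RSK) shape of a matrix with i.i.d.\ exponential entries, whose first row is a last passage time. Byun, Jung and Mazzuca \cite{BJM26} derived a $q$-deformation of this law, and pointed to last passage percolation (LPP) with non-identically distributed weights as a setting which it should govern. This connection was developed in \cite{BJS26}.

For Wishart matrices, the limiting spectrum is known for a general variance profile; see e.g.\ \cite{HLN07}. For the RSK shape, the determinantal methods require the parameter of each entry to be the product of a row factor and a column factor. Outside this class, there are variational formulas for the first row \cite{DZ95,RT08,Ca15}. For the whole shape, Sj\"ostrand \cite{Sj23} proved that permutations sampled from a density have a limit shape which solves a variational problem. He left the integrand of that problem undetermined, and conjectured its form.

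In this work, we determine the limit for an arbitrary profile. We proceed in three steps:
\begin{itemize}
\item[(A)] \textbf{an exact solution for any number of disjoint paths on a cylinder};
\item[(B)] \textbf{a variational principle with an explicit integrand};
\item[(C)] \textbf{explicit limit laws for profiles that are not of product form}.
\end{itemize}
All three are governed by the following function. It plays the role that the local entropy of Cohn, Kenyon and Propp \cite{CKP01} plays for random tilings.

\begin{defn}[\textbf{Surface tension of geometric LPP}]
Let $\T=\{(s,t): s,t\ge0,\ s+t\le1\}$. For $\m\ge0$ and $(s,t)\in\T$, set
\begin{equation}\label{def sigma}
\sigma_\m(s,t):=\m-\Big(\sqrt{\m(1-s)(1-t)}-\sqrt{(1+\m)\,st}\Big)_+^2 .
\end{equation}
\end{defn}

Here $\m$ is the mean of the weights, while $s$ and $t$ are the densities of horizontal and vertical edges used by the paths. For small $(s,t)$, the function \eqref{def sigma} reduces at leading order to the one-path shape function $\m(s+t)+2\sqrt{\m(1+\m)st}$ of \cite{Jo00}. When the positive part vanishes, the paths collect asymptotically all of the weight. We call such slopes \emph{saturated}.

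\subsection{The $q$-LUE and disjoint paths revisited}

Let $w=(w_{ij})_{i,j\ge1}$ be an array of non-negative integers with finite sum, and let $\nu_1\ge\nu_2\ge\cdots$ be its RSK shape. A \emph{chain} is a set of sites that is totally ordered in the coordinatewise order. By Greene's theorem \cite{Gr74}, $\nu_1+\dots+\nu_k$ is the largest weight of a union of $k$ chains.

Suppose that the entries are independent and geometric, so that $\mathbb P(w_{ij}=l)=(1-p_{ij})p_{ij}^l$ for $l\ge0$. If $p_{ij}$ is of product form, then $\nu$ follows a Schur measure \cite{Ok01}. In particular, let
\begin{equation}\label{q profile}
p_{ij}=q^{\alpha+i+j-1}\mathbf 1_{\{i\le N\}},\qquad q=e^{-\lambda/N},\qquad \alpha=cN+d,
\end{equation}
with $\lambda>0$, $c\ge0$ and $d\in\mathbb N$. By the principal specialisation of Schur functions, the points $x_i=q^{\nu_i+N-i}$, $1\le i\le N$, have law proportional to
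\[
\prod_{i<j}(x_i-x_j)^2\prod_i x_i^{\alpha+1}(qx_i;q)_\infty .
\]
This is the little $q$-Laguerre unitary ensemble ($q$-LUE), with one factor $x_i$ coming from the Jackson measure. Its limiting density is the $q$-deformed Marchenko-Pastur law $\rho^{(c)}$ \cite[Theorem~1.2]{BJM26}.

For general parameters we describe the paths by their heights. The \emph{slope} of a Lipschitz function $h$ on a convex planar set is $\slope(h)=(\partial_yh,-\partial_xh)$. We call $h$ \emph{admissible} if $\slope(h)\in\T$ almost everywhere. Identify the site $(i,j)$ with the square $[i-1,i]\times[j-1,j]$, and cut each square into two triangles along its anti-diagonal. A \emph{height function} is an admissible function that is affine on each triangle and integer-valued at the lattice points. For admissible $h$, we write
\begin{equation}\label{def W}
\occ_{ij}(h)=h(i-1,j)-h(i,j-1)\in[0,1],\qquad W(h)=\sum_{i,j}w_{ij}\occ_{ij}(h).
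\end{equation}
The half-integer level lines of a height function are disjoint up-right paths, and $W(h)$ is the total weight of the sites that they visit.

\subsection{Main results}

We begin with $k$ disjoint paths on a cylinder of circumference $n$, where $1\le k<n$. Let
\[
\cC=\{\bx\in\Z^k: x_1<\dots<x_k<x_1+n\},\qquad x_0:=x_k-n,\qquad |\bx|=x_1+\dots+x_k .
\]
Write $\by\preceq\bx$ if $x_{i-1}<y_i\le x_i$ for $1\le i\le k$. For an $n$-periodic sequence $u$, put
\[
u(\by,\bx)=\sum_{i=1}^k(u_{y_i}+u_{y_i+1}+\dots+u_{x_i}).
\]
This is the weight collected in a row by paths that enter it at $\by$ and leave it at $\bx$. Let $u^1,u^2,\dots$ be periodic rows whose entries $u^j_x$, $x\in\Z/n\Z$, are i.i.d.\ geometric with parameter $p\in(0,1)$. Given an integer $L\ge0$, we charge $L/n$ for each horizontal step, and define
\begin{equation}\label{def GM}
G_M=\max_{\bx^0\preceq\dots\preceq\bx^M}\Big\{\sum_{j=1}^Mu^j(\bx^{j-1},\bx^j)-\frac Ln\big(|\bx^M|-|\bx^0|\big)\Big\}.
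\end{equation}
We denote by $\dim_n(\nu)$ the number of semistandard tableaux of shape $\nu$ with entries at most $n$.

\begin{thm}[\textbf{Disjoint paths on a cylinder}]\label{Thm_cylinder}\leavevmode
\begin{itemize}
\item[\textup{(A)}] \textup{\textbf{(Closed formula)}} As $M\to\infty$, we have $\E G_M=\gamma M+O(1)$, where
\begin{equation}\label{gamma formula}
\gamma=\frac{(1-p)^n}{\dim_n(L^k)}\sum_{l=0}^\infty\sum_{l'=0}^L l\,p^{\,l+l'}\dim_n(L+l,L^{k-1},l').
\end{equation}
\item[\textup{(B)}] \textup{\textbf{(Large-$n$ limit)}} Let $n\to\infty$ with $k/n\to t\in(0,1)$ and $L/n\to\mu\ge0$. Then $\gamma/n$ converges to the unique positive solution $J=J(t,\mu)$ of
\begin{equation}\label{J equation}
p\,(J+t)(J+\mu+1)=J(J+\mu+t).
\end{equation}
Furthermore, with $\m=p/(1-p)$ and $0<s<1-t$, we have
\begin{equation}\label{Legendre}
\inf_{\mu\ge0}\big(J(t,\mu)+\mu s\big)=\sigma_\m(s,t).
\end{equation}
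\end{itemize}
\end{thm}

Next, let $w=w^{(N)}$ have independent geometric entries. Our only assumption is that
\begin{equation}\label{assumption}
\E\,w_{\lceil Nx\rceil,\lceil Ny\rceil}\to\m(x,y)\qquad\text{in }L^1(\R_+^2).
\end{equation}
For $\kappa\ge0$, let $\cH_\kappa$ be the set of admissible functions $\R_+^2\to[0,\kappa]$. It is convex, and compact for locally uniform convergence. Define
\begin{equation}\label{def E F}
\cE(g)=\iint_{\R_+^2}\sigma_{\m(x,y)}\big(\slope(g)\big)\,dx\,dy,\qquad \cF(\kappa)=\sup_{g\in\cH_\kappa}\cE(g).
\end{equation}
For $\cU\subset\cH_\kappa$, let $F_N(\cU)$ be the supremum of $N^{-2}W(h)$ over the height functions $h$ with $N^{-1}h(N\,\cdot)\in\cU$. The supremum of the empty set is $-\infty$.

\begin{thm}[\textbf{Marchenko-Pastur law for an arbitrary profile}]\label{Thm_main}
Assume \eqref{assumption} and let $\kappa>0$. The supremum in \eqref{def E F} is attained, $\cF$ is concave, and the following hold as $N\to\infty$.
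\begin{itemize}
\item[\textup{(A)}] \textup{\textbf{(Variational principle)}} For every $\cU\subset\cH_\kappa$ and $\varepsilon>0$, with probability tending to one,
\[
\sup_{\operatorname{int}\cU}\cE-\varepsilon\le F_N(\cU)\le\sup_{\overline\cU}\cE+\varepsilon .
\]
\item[\textup{(B)}] \textup{\textbf{(Limit of the RSK shape)}} In probability,
\[
\frac{\nu_1+\dots+\nu_{\lfloor\kappa N\rfloor}}{N^2}\to\cF(\kappa),\qquad \frac{\nu_{\lfloor\kappa N\rfloor}}{N}\to\cF'(\kappa),
\]
the latter wherever the derivative exists.
\item[\textup{(C)}] \textup{\textbf{(Limit of the optimal paths)}} Fix a neighbourhood in $\cH_\kappa$ of the set of maximisers of $\cE$. With probability tending to one, it contains $N^{-1}h(N\,\cdot)$ for every height function $h$ that attains $F_N(\cH_\kappa)$.
\end{itemize}
\end{thm}

Thus $N^{-1}\sum_i\delta_{\nu_i/N}$ converges vaguely on $(0,\infty)$ to the image of Lebesgue measure under $\cF'$. We record two cases in which this limit is explicit. The second one lies outside the class of Schur measures.

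\begin{cor}[\textbf{The $q$-deformed law and band matrices}]\label{Cor_examples}\leavevmode
\begin{itemize}
\item[\textup{(A)}] Let $\m(x,y)=(e^{\lambda(c+x+y)}-1)^{-1}\mathbf 1_{\{x\le1\}}$. If $U$ is uniform on $(0,1)$, then $\exp(-\lambda(\cF'(U)+1-U))$ has density $\rho^{(c)}$.
\item[\textup{(B)}] Let $f\ge0$ be integrable and supported in $[-x_0,x_0]$, and let
\[
\m(x,y)=f(y-x)\mathbf 1_{\{x_0\le x+y\le x_0+\ell\}}.
\]
Put $A=\sqrt f$ and $B=\sqrt f+\sqrt{1+f}$. Then for every $\xi>0$, in probability,
\begin{equation}\label{band law}
\frac1N\#\{i:\nu_i>\xi N\}\to\int_\R\frac{(\ell A(x)B(x)-\xi)_+}{\ell B(x)^2}\,dx .
\end{equation}
\end{itemize}
\end{cor}

In particular, if $f$ is constant on an interval and vanishes elsewhere, the limit law is uniform.

Our last result concerns random permutations. Sample $n$ independent points from a probability density $\rho$ on a square $Q$ with sides parallel to the axes. Let $\nu$ be the Robinson--Schensted shape of the permutation that they define.

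\begin{thm}[\textbf{Permutations sampled from a density}]\label{Thm_perm}
Let $r>0$ and $n\to\infty$.
\begin{itemize}
\item[\textup{(A)}] \textup{\textbf{(Explicit variational formula)}} In probability,
\begin{equation}\label{perm formula}
\frac{\nu_1+\dots+\nu_{\lfloor r\sqrt n\rfloor}}{n}\to\sup_h\iint_Q\Big(\rho-\big(\sqrt\rho-\sqrt{st}\big)_+^2\Big)\,dx\,dy ,
\end{equation}
where $h$ runs over the Lipschitz functions $Q\to[0,r]$ whose slope $(s,t)$ satisfies $s,t\ge0$.
\item[\textup{(B)}] \textup{\textbf{(Triangular limit shape)}} If $\rho$ is uniform on the diamond $|x|+|y|<1$, then $\nu_{\lfloor r\sqrt n\rfloor}/\sqrt n\to(\sqrt2-r)_+$ in probability.
\end{itemize}
\end{thm}

Part (B) is the conjecture of Sj\"ostrand \cite{Sj23}, who derived from it explicit limit surfaces for uniform permutations.

\subsection{Discussions and related works}

\begin{rem}[The phase transition of the $q$-LUE]
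The density $\rho^{(c)}$ has a saturated region exactly when $e^{-\lambda}(1+e^{-c\lambda})<1$ \cite{BJM26}. This threshold is visible in \eqref{def sigma}. For $\vartheta>0$, take the function on $[0,1]\times\R_+$ whose slope satisfies
\[
\frac t{1-t}=\vartheta e^{-\lambda x},\qquad \frac s{1-s}=\vartheta^{-1}e^{-\lambda(c+y)} .
\]
It is admissible, and for the profile in Corollary~\ref{Cor_examples} (A) it is saturated everywhere. The length of its range is
\[
\kappa_\vartheta=\frac1\lambda\log\frac{(1+\vartheta)(\vartheta+e^{-c\lambda})}{\vartheta(1+\vartheta e^{-\lambda})},
\]
so $\cF'$ vanishes beyond $\kappa_\vartheta$. One has $\kappa_\vartheta<1$ for some $\vartheta$ precisely when $e^{-\lambda}(1+e^{-c\lambda})<1$.
\end{rem}

\begin{rem}[Exponential weights]
Theorem~\ref{Thm_main} also holds for exponential weights, with $\nu$ defined by Greene's formula and $\sigma_\m$ replaced by
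\[
\m\Big(1-\big(\sqrt{(1-s)(1-t)}-\sqrt{st}\big)^2\Big).
\]
Indeed, the first step in Subsection~\ref{Subsec_main} reduces the claim to compactly supported step profiles. For these, $\lfloor Kw_{ij}\rfloor$ is geometric, it differs from $Kw_{ij}$ by at most one, and we let $K\to\infty$. A constant profile on a rectangle then gives the classical Marchenko-Pastur law.
\end{rem}

\begin{rem}[Many paths in a random medium]
Disjoint paths correspond to lozenge tilings, so $\sigma_\m$ is the ground state energy per site of a disordered dimer model. For continuum lines in a random medium, the free energy was predicted by Kardar \cite{Ka87} using replicas. Variational problems for many non-intersecting polymers were proposed in \cite{JO20}, and the exponents for $k$ disjoint geodesics were found in \cite{BGHH22}. Our use of stationary fields in Section~\ref{Section_var} follows the homogenisation approach to a single path; cf.\ \cite{GRS16}.
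\end{rem}

\begin{rem}[Origin of the exact solution]
The ideas behind Theorem~\ref{Thm_cylinder} (A) come from the theory of box-ball systems. Kuniba, Lyu and Okado \cite{KLO18} studied Markov chains on rectangular tableaux driven by the combinatorial $R$-matrix, and found their stationary laws and mean energies. The relation between box-ball invariants and paths on a cylinder was put forward in \cite{LPS18}; see also \cite{IMS23}. The map in Subsection~\ref{Subsec_step} is in substance a case of Frieden's geometric $R$-matrix \cite{Fr21}. Lemma~\ref{Lem_tableau} is the expansion of the Marsh--Rietsch superpotential \cite{MR20}, and the reversal in Subsection~\ref{Subsec_reverse} is a form of the twist \cite{MS16}. We give direct proofs in the form that we need. To our knowledge, the formula \eqref{def sigma} and Theorems~\ref{Thm_main} and~\ref{Thm_perm} are new.
\end{rem}

\begin{rem}[Further questions]
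Our limit theorems are laws of large numbers, and we do not address fluctuations. We also do not claim that $\cE$ has a unique maximiser. This can fail, since $\sigma_\m$ is constant on the saturated slopes.
\end{rem}

\subsection*{Organisation of the paper}
Section~\ref{Section_cyl} solves the cylinder model. In Section~\ref{Section_var}, we identify the surface tension and prove Theorem~\ref{Thm_main} and Corollary~\ref{Cor_examples}. Section~\ref{Section_perm} treats permutations. Appendix~\ref{App} contains a computation with Pl\"ucker relations.

\section{Proof of Theorem~\ref{Thm_cylinder}}\label{Section_cyl}

The passage value, as a function of the $k$ endpoints, evolves as a Markov chain when rows are added. We show that this chain preserves a finite family of functions indexed by rectangular tableaux, and that the uniform law on this family is stationary. Both facts are obtained by taking degrees in identities from linear algebra.

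\subsection{Positive frames and rectangular tableaux}

Let $\K=\R(X)$, ordered by the sign of a rational function for large $X$. For positive $f,g\in\K$, we have $\deg(fg)=\deg f+\deg g$ and $\deg(f+g)=\max(\deg f,\deg g)$. Put $k'=n-k$ and $z=2X^L$, and let $\mathcal Q$ be the space of sequences $f:\Z\to\K$ with $f_{x+n}=(-1)^{k-1}zf_x$.

A \emph{frame} is a $k$-dimensional subspace of $\mathcal Q$. After choosing a basis, we write it as a sequence $v$ of vectors $v_x\in\K^k$. Set
\[
[\bx]=\det(v_{x_1},\dots,v_{x_k}),\qquad \tau_x=[x-k+1,\dots,x].
\]
Ratios of brackets do not depend on the basis, and
\begin{equation}\label{cyclic}
[x_2,\dots,x_k,x_1+n]=z\,[x_1,\dots,x_k].
\end{equation}
The frame is \emph{positive} if the brackets $[\bx]$, $\bx\in\cC$, are non-zero and have a common sign. For $0\le i\le k$ and $0\le j\le k'$, define
\[
P_{i,j}=\frac{[i-k+1,\dots,0,\;j+1,\dots,j+i]}{\tau_0}.
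\]
Then $P_{0,j}=1$, and $P_{i,k'}=z^i$ by \eqref{cyclic}. Up to powers of $z$, the remaining $kk'$ ratios are the solid minors of a $k\times k'$ matrix that meet its last row or last column. We use the following classical fact about such minors; see \cite{FZ00}, and \cite{Sc06,MS16} for the Grassmannian formulation.

\begin{lem}\label{Lem_chart}
Any non-zero values of $P_{i,j}$, $1\le i\le k$, $0\le j<k'$, are taken by exactly one frame. For $\bx\in\cC$, the ratio $[\bx]/\tau_0$ is a non-zero Laurent polynomial in these $P_{i,j}$ and $z$, with non-negative coefficients.
\end{lem}

For a positive frame, put
\[
Y_{i,j}=\frac{P_{i,j}}{P_{i-1,j+1}},\qquad \pi_{i,j}=\deg Y_{i,j}\qquad(1\le i\le k,\ 0\le j<k').
\]
We call $\pi$ the \emph{type} of the frame. The $P_{i,j}$ are monomials in the $Y_{i,j}$ and $z$. By Lemma~\ref{Lem_chart}, every $\pi\in\Z^{k\times k'}$ is the type of a positive frame, and the function
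\[
\Psi_\pi(\bx):=\deg\big([\bx]/\tau_0\big),\qquad\bx\in\cC,
\]
depends only on $\pi$. Conversely, $\Psi_\pi$ determines $\pi$.

Let $\cT$ be the set of integer arrays with $0\le\pi_{i,j}\le L$ that are non-increasing in $i$ and non-decreasing in $j$. These are the Gelfand--Tsetlin patterns of the semistandard tableaux of shape $(L^k)$ with entries at most $n$. Here $\pi_{i,j}$ counts the entries not exceeding $i+j$ in the $i$-th row. Define the $n$-periodic sequence
\[
\omega_x=\frac{[x-k,\;x-k+2,\dots,x]}{\tau_x}.
\]

\begin{lem}\label{Lem_tableau}
A positive frame has type in $\cT$ if and only if $\deg\omega_x\le0$ for all $x$.
\end{lem}

The proof is given in Appendix~\ref{App}.

\subsection{Adding a row}\label{Subsec_step}

Let $(\Sh f)_x=f_{x-1}$. A \emph{row} is an $n$-periodic sequence $a$ of positive elements of $\K$ with $a_1\cdots a_n\ne z$. Every $u\in\Z^n$ is the degree of a row, namely of $a_x=X^{u_x}$. The operator $A_a=a^{-1}-\Sh$ is invertible on $\mathcal Q$, because a solution of $A_af=0$ satisfies $f_{x+n}=a_1\cdots a_nf_x$. Given a positive frame $v$, we define the frame $v'$ by $A_av'=v$. Primes will refer to $v'$.

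\begin{lem}\label{Lem_transfer}
The frame $v'$ is positive. If $v$ has type $\pi$ and $u=\deg a$, then the type $\pi'$ of $v'$ is determined by
\begin{equation}\label{transfer}
\max_{\by\preceq\bx}\big\{\Psi_\pi(\by)+u(\by,\bx)\big\}=\Psi_{\pi'}(\bx)+H(\pi,u),\qquad\bx\in\cC,
\end{equation}
where $H(\pi,u)$ is the value of the left-hand side at $\bx=(1-k,\dots,0)$.
\end{lem}

\begin{proof}
Write $a(y,x)=a_y\cdots a_x$. Iterating $v'_x=a_x(v_x+v'_{x-1})$ gives
\[
v'_{x_i}-a(x_{i-1}+1,x_i)\,v'_{x_{i-1}}=\sum_{x_{i-1}<y\le x_i}a(y,x_i)\,v_y,\qquad 1\le i\le k .
\]
We take the determinant of these $k$ vectors. Since $v'_{x_0}=(-1)^{k-1}z^{-1}v'_{x_k}$, we obtain
\[
\big(1-(-1)^{k-1}z^{-1}a_1\cdots a_n\big)\,[\bx]'=\sum_{\by\preceq\bx}[\by]\prod_{i=1}^ka(y_i,x_i).
\]
The prefactor is non-zero and independent of $\bx$. Every $\by$ in the sum lies in $\cC$, so all terms have the same sign. Taking degrees gives \eqref{transfer}.
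\end{proof}

If all $\tau_x$ are non-zero, the frame $v$ is the kernel of a unique operator $D=\sum_{i=0}^kd_i(x)\Sh^i$ with $d_k=(-1)^k$. Its coefficients are $n$-periodic, and by Cramer's rule
\[
d_0(x)=\tau_{x-1}/\tau_x,\qquad d_{k-1}(x)=(-1)^{k-1}\omega_x .
\]
Define
\begin{equation}\label{a prime}
a'_x=a_x\,d'_0(x)/d_0(x).
\end{equation}
The product of $d_0$ over a period is $z^{-k}$ for both frames. Hence $a'_1\cdots a'_n=a_1\cdots a_n$, and $a'$ is again a row. We claim that
\begin{equation}\label{refactor}
DA_a=A_{a'}D'.
\end{equation}
Indeed, the two sides have the same coefficients of $\Sh^0$ and of $\Sh^{k+1}$, and both annihilate $v'$. Their difference is then a linear relation among $v'_{x-k},\dots,v'_{x-1}$, so it vanishes. Comparing the coefficients of $\Sh^k$ in \eqref{refactor}, we find
\begin{equation}\label{conservation}
a_{x-k}^{-1}+\omega_x=(a'_x)^{-1}+\omega'_{x-1}.
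\end{equation}

Write $\Theta(v,a)=(v',a')$. By \eqref{transfer} and \eqref{a prime}, the pair $(\pi',u')$, where $u'=\deg a'$, depends only on $(\pi,u)$. Thus $\Theta$ induces a map $\theta(\pi,u)=(\pi',u')$ on $\Z^{k\times k'}\times\Z^n$.

All four terms of \eqref{conservation} are positive. If those on the left have degree at most zero, so do those on the right. By Lemma~\ref{Lem_tableau}, it follows that $\theta$ maps each of the finite sets
\begin{equation}\label{finite sets}
\cT\times\{u\in\Z_{\ge0}^n: u_1+\dots+u_n=l\},\qquad l\ge0,
\end{equation}
into itself.

\subsection{Reversal and stationarity}\label{Subsec_reverse}

We regard difference operators as lower triangular matrices indexed by $\Z$, and put $B^\dagger(x,y)=B(-y,-x)$. This involution reverses products and fixes $\Sh$. It sends $A_a$ to $A_{a^\dagger}$, where $a^\dagger_x=a_{-x}$.

\begin{lem}\label{Lem_dagger}
If $D$ is the operator of a positive frame $v$, then $D^\dagger$ is the operator of a positive frame $v^\dagger$. The type of $v^\dagger$ depends only on the type of $v$.
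\end{lem}

\begin{proof}
We first derive a formula that holds for any frame with all $\tau_x\ne0$. Let $\Gamma$ be the lower triangular inverse of $D$, and consider the linear forms
\[
\eta_y=\det(v_{y-k+1},\dots,v_{y-1},\,\cdot\,)/\tau_{y-1}.
\]
The sequence $x\mapsto\eta_y(v_x)$ lies in $\ker D$, vanishes for $y-k<x<y$, and equals $1/d_0(y)$ at $x=y$. Hence $\Gamma(x,y)=\eta_y(v_x)$ for $x>y-k$. For $1\le i\le k$ and $x\ge y$, we claim that
\begin{equation}\label{minor}
\det\big(\Gamma(x+b,y+b')\big)_{b,b'=1}^i=\frac{[y+i-k+1,\dots,y,\;x+1,\dots,x+i]}{\tau_y}.
\end{equation}
Both sides are alternating multilinear forms in $v_{x+1},\dots,v_{x+i}$. Both vanish if one argument is replaced by one of $v_{y+i-k+1},\dots,v_y$, so they are proportional. At the arguments $v_{y+1},\dots,v_{y+i}$, the matrix on the left is triangular and both sides equal $\tau_{y+i}/\tau_y$. This proves \eqref{minor}.

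Now let $v$ be positive. For $x\ge y+k$, the identity $\Gamma D=I$ reads $\sum_id_i(y+i)\eta_{y+i}(v_x)=0$. These $v_x$ span $\K^k$, so $D^\dagger$ annihilates the sequence $v^\dagger_x:=\eta_{-x}$. From the definition of $\eta_y$, we have $v^\dagger_{x+n}=(-1)^{k-1}zv^\dagger_x$. By \eqref{minor} with $i=k$ and $x=y$, any $k$ consecutive forms $\eta_y$ are independent. Thus $v^\dagger$ is a frame with all $\tau^\dagger_x\ne0$, and its operator is $D^\dagger$.

The inverse of $D^\dagger$ is $\Gamma^\dagger$. Applying \eqref{minor} first to $v^\dagger$ and then to $v$, we obtain
\[
P^\dagger_{i,j}=\det\big(\Gamma^\dagger(j+b,b')\big)_{b,b'=1}^i=\frac{[-j-k,\dots,-j-i-1,\;-i,\dots,-1]}{\tau_{-j-i-1}} .
\]
For $0\le j\le k'$, the tuple in the numerator lies in $\cC$. Therefore $P^\dagger_{i,j}$ is positive, and its degree is determined by the type of $v$. Lemma~\ref{Lem_chart} completes the proof.
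\end{proof}

\begin{prop}\label{Prop_stationary}
Let $\pi$ be uniform on $\cT$, and let $u_1,\dots,u_n$ be i.i.d.\ geometric and independent of $\pi$. Then $\theta(\pi,u)$ has the same law as $(\pi,u)$.
\end{prop}

\begin{proof}
Applying $\dagger$ to \eqref{refactor} gives $D'^\dagger A_{a'^\dagger}=A_{a^\dagger}D^\dagger$. Hence $A_{a'^\dagger}$ maps $\ker D^\dagger$ into $\ker D'^\dagger$. The map is onto, since $A_{a'^\dagger}$ is injective on $\mathcal Q$ and both kernels have dimension $k$. It follows that
\[
\Theta(v'^\dagger,a'^\dagger)=(v^\dagger,a^\dagger).
\]
In other words, $\dagger\circ\Theta$ is an involution. By Lemma~\ref{Lem_dagger}, we may pass to degrees, and we conclude that $\theta$ is injective. So $\theta$ permutes each of the sets \eqref{finite sets}. The law of $(\pi,u)$ is uniform on each of them, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_cylinder} (A)}

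Let $\pi^0$ be uniform on $\cT$ and independent of the rows. Let $\pi^j$ be the first component of $\theta(\pi^{j-1},u^j)$. By Proposition~\ref{Prop_stationary}, the pairs $(\pi^{j-1},u^j)$ all have the same law. Iterating \eqref{transfer}, for each fixed $\bx^M$ we have
\[
\max_{\bx^0\preceq\dots\preceq\bx^M}\Big\{\Psi_{\pi^0}(\bx^0)+\sum_{j=1}^Mu^j(\bx^{j-1},\bx^j)\Big\}=\Psi_{\pi^M}(\bx^M)+\sum_{j=1}^MH(\pi^{j-1},u^j).
\]
The function $\Psi_\pi(\bx)-\frac Ln|\bx|$ is invariant under the shift in \eqref{cyclic}, which has finitely many orbits on $\cC$. It is therefore bounded, uniformly in $\pi\in\cT$. Consequently, $G_M$ differs from $\sum_jH(\pi^{j-1},u^j)$ by at most a constant, and $\gamma=\E H(\pi,u)$.

It remains to compute $\E H$. The tuples $\by\preceq(1-k,\dots,0)$ are $(x-n,2-k,\dots,0)$ with $1\le x\le k'+1$. By \eqref{cyclic}, such a tuple satisfies $\Psi_\pi(\by)=\deg P_{1,x-1}-L$. Moreover, $\deg P_{1,x-1}$ is the number $N_x$ of entries not exceeding $x$ in the first row of the tableau $\pi$. Since $N_x=L$ for $x\ge k'+1$, we obtain
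\[
L+H(\pi,u)=\max_{1\le x\le n}\big(N_x+u_x+\dots+u_n\big).
\]
By Schensted's theorem, this is the length of the first row after the word $1^{u_1}\cdots n^{u_n}$ is row-inserted into $\pi$.

By the Pieri bijection \cite[Chapters~1--2]{Fu97}, this insertion maps the pairs $(\pi,u)$ bijectively onto the tableaux of shapes $(L+l,L^{k-1},l')$, with $l\ge0$ and $0\le l'\le L$. Here $l=H(\pi,u)$ and $l+l'=u_1+\dots+u_n$. Each such tableau has probability $(1-p)^np^{\,l+l'}/\dim_n(L^k)$, which gives \eqref{gamma formula}. \qed

\subsection{Proof of Theorem~\ref{Thm_cylinder} (B)}

By Weyl's dimension formula, the conditional law of $l$ given $l'$ is proportional to
\[
\varpi(l)=p^l\,(L+l-l'+k)\prod_{i=1}^{k-1}(l+i)\prod_{i=k+1}^{n-1}(L+l+i).
\]
The ratio
\[
\frac{\varpi(l+1)}{\varpi(l)}=p\,\frac{L+l-l'+k+1}{L+l-l'+k}\cdot\frac{l+k}{l+1}\cdot\frac{L+l+n}{L+l+k+1}
\]
is non-increasing in $l$. At $l=\lfloor yn\rfloor$ with $y>0$, it converges, uniformly in $l'$, to
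\[
p\,\frac{(y+t)(y+\mu+1)}{y(y+\mu+t)}.
\]
This function decreases strictly from $\infty$ to $p$, and equals one at $y=J$. Thus for each $\varepsilon>0$, the weights $\varpi$ increase geometrically below $(J-\varepsilon)n$ and decrease geometrically above $(J+\varepsilon)n$, at rates that are uniform in $l'$ and large $n$. It follows that $\gamma/n\to J$.

To prove \eqref{Legendre}, put $\zeta=p(J+t)/J=(J+\mu+t)/(J+\mu+1)$. Then
\[
J=\frac{pt}{\zeta-p},\qquad J+\mu=\frac{1-t}{1-\zeta}-1 .
\]
As $\mu$ increases from $0$ to $\infty$, the parameter $\zeta$ increases from $\zeta_0=p+t(1-p)$ to $1$. Moreover,
\[
J+\mu s=\frac{pt(1-s)}{\zeta-p}+\frac{s(1-t)}{1-\zeta}-s .
\]
The right-hand side is convex in $\zeta\in(p,1)$ and equals $\m$ at $\zeta_0$. Its derivative at $\zeta_0$ has the sign of $st-p(1-s)(1-t)$. If this sign is non-negative, the infimum is $\m$. Otherwise the infimum is the unconstrained minimum
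\[
\frac{\big(\sqrt{pt(1-s)}+\sqrt{s(1-t)}\big)^2}{1-p}-s=\frac{p-\big(\sqrt{p(1-s)(1-t)}-\sqrt{st}\big)^2}{1-p}.
\]
In both cases it equals $\sigma_\m(s,t)$. \qed

\section{Proofs of Theorem~\ref{Thm_main} and Corollary~\ref{Cor_examples}}\label{Section_var}

The weight \eqref{def W} is linear in $h$, and admissibility is a convex condition. This allows us to work with real-valued functions and to average them.

\subsection{Height functions}

A function on the lattice extends to an admissible function, affine on each triangle, if and only if
\begin{equation}\label{three ineq}
h(i,j-1)\le h(i,j),\qquad h(i,j)\le h(i-1,j),\qquad h(i-1,j)\le h(i,j-1)+1 .
\end{equation}
Every admissible function satisfies \eqref{three ineq}. An admissible function on a rectangle extends admissibly to the plane, by composition with the nearest-point projection.

\begin{lem}\label{Lem_round}\leavevmode
\begin{itemize}
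\item[\textup{(i)}] Let $h$ be admissible and let $U$ be uniform on $[0,1)$. Then the lattice values $\lfloor h+U\rfloor$ define a height function, and their expectations are the lattice values of $h$.
\item[\textup{(ii)}] The sum $\nu_1+\dots+\nu_k$ is the maximum of $W(h)$ over the height functions with $0\le h\le k$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) holds because rounding preserves \eqref{three ineq}.

For (ii), let $h$ be a height function with values in $[0,k]$. If $(i,j)$ is occupied and $i<i'$, $j>j'$, then $h(i-1,j)>h(i,j-1)\ge h(i'-1,j')$. So the occupied sites with a given value of $h(i-1,j)\in\{1,\dots,k\}$ form a chain.

Conversely, let $C$ be a union of $k$ chains. Let $h(x,y)$ be the largest size of an antichain in $C\cap\{i>x,\ j\le y\}$. Then $0\le h\le k$, and the first two inequalities in \eqref{three ineq} are clear. An antichain in $\{i'\ge i,\ j'\le j\}$ has at most one site with $i'=i$ or $j'=j$, which gives the third. If $(i,j)\in C$, this site can be added to any antichain in $\{i'>i,\ j'<j\}$, so $\occ_{ij}(h)=1$. Greene's theorem completes the proof.
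\end{proof}

\subsection{Stationary height functions}

In this subsection and the next, the weights are i.i.d.\ geometric with mean $\m>0$. We write $W_B$ for the sum \eqref{def W} restricted to a lattice rectangle $B$.

A \emph{stationary pair} $(w,h)$ consists of such weights on $\Z^2$ and a random admissible function $h$ on $\R^2$. We require that $h$ be affine on each triangle, that $h(0,0)=0$, and that the joint law of $w$ and the increments of $h$ be invariant under lattice shifts. The \emph{mean slope} of the pair is $(\E h(0,1),-\E h(1,0))$. Define
\[
\sigma^*(s,t)=\sup\big\{\E[w_{11}\occ_{11}(h)]:(w,h)\text{ is stationary with mean slope }(s,t)\big\}.
\]
Taking mixtures shows that $\sigma^*$ is concave on $\T$. The laws of stationary pairs form a compact set, on which the mean slope and $\E[w_{11}\occ_{11}]$ are continuous. Hence the supremum is attained and $\sigma^*$ is upper semicontinuous. Clearly $0\le\sigma^*\le\m$, and $\sigma^*=\m$ when $s+t=1$.

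\begin{lem}\label{Lem_upper}
Let $B_n$ be lattice rectangles both of whose sides tend to infinity. Let $h_n$ be a random admissible function on $B_n$, affine on each triangle, with an arbitrary dependence on the weights. If $|B_n|^{-1}\E\iint_{B_n}\slope(h_n)\to(s,t)$, then
\[
\limsup_{n\to\infty}|B_n|^{-1}\E W_{B_n}(h_n)\le\sigma^*(s,t).
\]
\end{lem}

\begin{proof}
Consider the weights and the increments of $h_n$ as seen from an independent uniform site of $B_n$. These laws are tight, and each subsequential limit is a stationary pair with mean slope $(s,t)$. The expectations of $w_{11}\occ_{11}$ converge along the subsequence, since $0\le\occ_{11}\le1$ and the law of $w_{11}$ is fixed.
\end{proof}

\begin{lem}\label{Lem_lower}
Let $\xi\in\T$ be at distance $d>0$ from $\partial\T$, and let $0<\delta<1/4$. For all large $\ell$, there is a random Lipschitz function $\phi$, defined jointly with the weights in $B=[0,\ell]^2$, with the following properties. It is supported in $B$, and $|\phi|\le\delta\ell$. For every deterministic Lipschitz function $g$ with $|\slope(g)-\xi|\le\delta d/2$ on $B$, the function $g+\phi$ is admissible on $B$, and
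\[
\E W_B(g+\phi)\ge\ell^2\big(\sigma^*(\xi)-7\delta\m\big).
\]
\end{lem}

\begin{proof}
Take a stationary pair attaining $\sigma^*(\xi)$, and replace $h$ by $\E[h\,|\,w]$. This preserves admissibility, stationarity, the mean slope and $\E[w_{11}\occ_{11}]$. The increments of $h$ are now functions of an i.i.d.\ field, so they are ergodic under each of the two coordinate shifts. The weights outside $B$ serve only as auxiliary randomness.

Let $\chi$ be the difference between $h$ and the linear function of slope $\xi$. By the ergodic theorem, $\E|\chi(x,y)|=o(|x|+|y|)$. Since $\chi$ is Lipschitz, the event
\[
\Omega=\Big\{\max_B|\chi|\le\delta^2d\ell/4\Big\}
\]
has probability tending to one. Choose a cutoff $0\le\psi\le1$ supported in $B$, equal to one on $B'=[\delta\ell,(1-\delta)\ell]^2$, and with $|\nabla\psi|\le2/(\delta\ell)$. Set $\phi=(1-\delta)\psi\chi\mathbf 1_\Omega$.

With $\beta=(1-\delta)\psi\mathbf 1_\Omega$, the slope of $g+\phi$ is within $\delta d$ of $(1-\beta)\xi+\beta\slope(h)$. This point of $\T$ is at distance at least $\delta d$ from $\partial\T$, so $g+\phi$ is admissible. On $\Omega$, at each site inside $B'$, we have $\occ(g+\phi)\ge\occ(h)-2\delta$. At all other sites we use $\occ\ge0$. Therefore
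\[
\E W_B(g+\phi)\ge\ell^2\big(\sigma^*(\xi)-6\delta\m\big)-o(\ell^2),
\]
which gives the claim.
\end{proof}

\subsection{Identification of the surface tension}

\begin{prop}\label{Prop_identify}
We have $\sigma^*=\sigma_\m$ on $\T$. In particular, $\sigma_\m$ is concave.
\end{prop}

\begin{proof}
Sequences $\bx^0\preceq\dots\preceq\bx^M$ correspond to height functions on $\R\times[0,M]$ with $h(x+n,y)=h(x,y)-k$. Under this correspondence, $x^j_i$ is the integer at which $h(\cdot,j)$ reaches the value $-i$ from above. With $B=[0,n]\times[0,M]$, the definition \eqref{def GM} becomes
\begin{equation}\label{GM height}
G_M=\max_h\Big\{W_B(h)-\frac Ln\sum_{x=1}^n\big(h(x,M)-h(x,0)\big)\Big\}.
\end{equation}
By Lemma~\ref{Lem_round} (i), the maximum is unchanged if we allow all admissible functions with this periodicity.

Fix $t\in(0,1)$ and $\mu\ge0$, and put $k=\lfloor tn\rfloor$ and $L=\lfloor\mu n\rfloor$. Choose $M=M(n)\ge n$ so large that $|\E G_M/M-\gamma|\le1$. Let $h_n$ be a maximising height function in \eqref{GM height}. Its average slope on $B$ is $(s_n,k/n)$, where $nMs_n$ is the sum in \eqref{GM height}. We pass to a subsequence along which $\E s_n$ converges. Lemma~\ref{Lem_upper} and Theorem~\ref{Thm_cylinder} (B) then give
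\[
J(t,\mu)\le\sup_{0\le s\le1-t}\big(\sigma^*(s,t)-\mu s\big).
\]

Conversely, let $0<s<1-t$, and let $g$ be linear with slope $(s,k/n)$. Take $M$ to be a multiple of $n$, and cut $B$ into $n\times n$ squares. On each square, add to $g$ a function $\phi$ from Lemma~\ref{Lem_lower} with $\xi=(s,t)$. This produces a competitor in \eqref{GM height}. Letting $M\to\infty$, we obtain $\gamma\ge n(\sigma^*(s,t)-7\delta\m)-Ls$ for large $n$. Together with the concavity of $\sigma^*$, this shows that
\[
J(t,\mu)=\sup_{0\le s\le1-t}\big(\sigma^*(s,t)-\mu s\big),\qquad\mu\ge0 .
\]

The concave function $\sigma^*(\cdot,t)$ attains its maximum $\m$ at $s=1-t$, so it is non-decreasing. At each interior point, it thus has a supporting line of some slope $\mu\ge0$. By \eqref{Legendre}, we conclude that $\sigma^*=\sigma_\m$ in the interior of $\T$. A concave upper semicontinuous function is continuous along segments, so the identity extends to $\partial\T$.
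\end{proof}

Two geometric variables can be coupled monotonically, and then $\E|w-\tilde w|=|\m-\tilde\m|$. Applying this coupling site by site to a stationary pair, we obtain
\begin{equation}\label{Lipschitz m}
|\sigma_\m(s,t)-\sigma_{\tilde\m}(s,t)|\le|\m-\tilde\m| .
\end{equation}

\subsection{Proof of Theorem~\ref{Thm_main}}\label{Subsec_main}

\noindent\textbf{(Step 1)} We reduce to step profiles. Let $\tilde\m$ be constant on the squares of a grid partition of a square $Q=[0,R]^2$, and zero outside $Q$. Let $\tilde w_{ij}$ be geometric with mean $\tilde\m(i/N,j/N)$, coupled monotonically with $w_{ij}$. Replacing $w$ by $\tilde w$ changes each $F_N(\cU)$ by at most $N^{-2}\sum|w_{ij}-\tilde w_{ij}|$. By \eqref{assumption}, the expectation of this bound tends to $\|\m-\tilde\m\|_{L^1}$. By \eqref{Lipschitz m}, the functional $\cE$ changes uniformly by at most the same amount. Step profiles are dense in $L^1$, so it suffices to prove (A) and the upper semicontinuity of $\cE$ for them.

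Let $\m$ be a step profile. Whenever $F_N(\cU)$ is finite, it is $N^{-2}$-Lipschitz in each weight. The Efron--Stein inequality then gives $\operatorname{Var}F_N(\cU)=O(N^{-2})$, so we only need to estimate expectations.

\smallskip
\noindent\textbf{(Step 2)} We prove the upper bound. For a grid partition $\mathcal P$ that refines the given one, let
\[
\cE_{\mathcal P}(g)=\sum_{B\in\mathcal P}|B|\,\sigma_{\m|_B}\Big(\frac1{|B|}\iint_B\slope(g)\Big).
\]
The average slope on $B$ depends only on the values of $g$ on $\partial B$, so $\cE_{\mathcal P}$ is continuous on $\cH_\kappa$. By Jensen's inequality, $\cE_{\mathcal P}\ge\cE$. By Lebesgue's differentiation theorem, $\cE_{\mathcal P}(g)\to\cE(g)$ as the mesh tends to zero. Hence $\cE$ is upper semicontinuous.

Suppose first that $\cU$ is closed and convex, and let $h_N$ attain $F_N(\cU)$. The deterministic functions $N^{-1}\E h_N(N\,\cdot)$ lie in $\cU$. Every subsequence thus has a further subsequence along which they converge to some $g\in\cU$. For $B\in\mathcal P$, we apply Lemma~\ref{Lem_upper} to a lattice square that fills $NB$ up to $O(N)$ sites. Along the subsequence, we obtain $\limsup\E F_N(\cU)\le\cE_{\mathcal P}(g)$. Refining $\mathcal P$ gives
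\[
\limsup_{N\to\infty}\E F_N(\cU)\le\sup_\cU\cE .
\]
For general $\cU$, we cover $\overline\cU$ by finitely many closed convex neighbourhoods on which $\cE\le\sup_{\overline\cU}\cE+\varepsilon/2$.

\smallskip
\noindent\textbf{(Step 3)} We prove the lower bound. Let $g\in\operatorname{int}\cU$. After enlarging $Q$, we may assume that $\cU$ contains every member of $\cH_\kappa$ that is uniformly close to $g$ on $Q$. Choose an affine function with slope in the interior of $\T$ and with values in $(0,\kappa)$ on $Q$. Mollify $g$, and take a convex combination with this affine function. In this way we obtain a smooth function $\tilde g$ on $Q$ that is arbitrarily close to $g$, both uniformly and in the value of $\cE$. Its slopes lie in a compact subset of the interior of $\T$, and its values lie in a compact subset of $(0,\kappa)$.

Fix a small $\delta$, and take $\mathcal P$ so fine that $N\tilde g(\cdot/N)$ satisfies the hypothesis of Lemma~\ref{Lem_lower} on each $NB$. Here $\xi=\xi_B$ is the slope of $\tilde g$ at the centre of $B$. Add to $N\tilde g(\cdot/N)$ the functions $\phi$ for lattice squares that fill the sets $NB$ up to $O(N)$ sites, omitting the squares on which $\m=0$. The result is admissible on $NQ$, and we extend it to the quadrant. By Lemma~\ref{Lem_round} (i), some rounding of it has at least the same weight. For small $\delta$ and large $N$, this rounding belongs to $\cU$ after rescaling. Hence
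\[
\liminf_{N\to\infty}\E F_N(\cU)\ge\sum_{B\in\mathcal P}|B|\big(\sigma_{\m|_B}(\xi_B)-7\delta\m|_B\big).
\]
Refining $\mathcal P$, letting $\delta\to0$, and letting $\tilde g\to g$, we obtain the lower bound in (A).

\smallskip
\noindent\textbf{(Step 4)} We return to a general profile. The supremum in \eqref{def E F} is attained by compactness and upper semicontinuity. Since $\cE$ is concave, so is $\cF$. By Lemma~\ref{Lem_round} (ii),
\[
F_N(\cH_\kappa)=N^{-2}(\nu_1+\dots+\nu_{\lfloor\kappa N\rfloor}),
\]
so (A) gives the first limit in (B). The second follows by taking difference quotients, since $\nu_i$ is non-increasing. Finally, on the complement of an open neighbourhood of the maximisers, the supremum of $\cE$ is strictly less than $\cF(\kappa)$. Applying (A) to this complement and to $\cH_\kappa$ proves (C). \qed

\subsection{Proof of Corollary~\ref{Cor_examples}}

The parameters \eqref{q profile} satisfy \eqref{assumption} with the profile in (A), by dominated convergence. By Theorem~\ref{Thm_main} (B), the particle $x_i=q^{\nu_i+N-i}$ with $i=\lfloor\kappa N\rfloor$ converges to $\exp(-\lambda(\cF'(\kappa)+1-\kappa))$ for almost every $\kappa\in(0,1)$. Comparing with \cite[Theorem~1.2]{BJM26} gives (A).

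For (B), note that $\sigma_f$ is concave and symmetric. With $\upsilon=(s+t)/2$, we therefore have
\[
\sigma_f(s,t)\le\sigma_f(\upsilon,\upsilon)=f-(A-B\upsilon)_+^2 .
\]
Use the coordinates $x+y$ and $\mathsf x=y-x$, in which the area element has a factor $1/2$. For $g\in\cH_\kappa$ we have $\upsilon=\partial_{\mathsf x}g$, so $\int\upsilon\,d\mathsf x\le\kappa$ on every anti-diagonal. Hence for $\xi>0$,
\[
\cE(g)-\xi\kappa\le\int_\R\max_{\upsilon\ge0}\Big\{\frac\ell2\big(f-(A-B\upsilon)_+^2\big)-\xi\upsilon\Big\}\,d\mathsf x .
\]
The maximum is attained at $\upsilon_\xi=(\ell AB-\xi)_+/(\ell B^2)\le1/2$. Equality holds when $g=\int_{-\infty}^{y-x}\upsilon_\xi$ and $\kappa=\kappa(\xi):=\int\upsilon_\xi$. Thus $\xi$ is a supergradient of $\cF$ at $\kappa(\xi)$. Since $\kappa(\xi)$ is continuous in $\xi$, it is the Lebesgue measure of both $\{\cF'>\xi\}$ and $\{\cF'\ge\xi\}$. Now \eqref{band law} follows from Theorem~\ref{Thm_main} (B). \qed

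\section{Proof of Theorem~\ref{Thm_perm}}\label{Section_perm}

\subsection{Proof of Theorem~\ref{Thm_perm} (A)}

By scaling, we may take $Q=[0,1]^2$. Put $k=\lfloor r\sqrt n\rfloor$. The sum $\Lambda=\nu_1+\dots+\nu_k$ is the largest number of points in a union of $k$ increasing sequences, so it changes by at most one when a point is added. We may therefore replace the sample by a Poisson process of intensity $n\rho$. The integrand
\[
\Phi_\rho(s,t)=\rho-(\sqrt\rho-\sqrt{st})_+^2
\]
is $1$-Lipschitz in $\rho$. By truncation, it is thus enough to treat a bounded intensity $\rho$, of any total mass. Below, $C$ depends only on $r$ and $\sup\rho$.

Fix a small $\varepsilon>0$, and divide $Q$ into $N^2$ equal cells, where $N=\lceil\sqrt n/\varepsilon\rceil$. Let $\Lambda'$ be the largest number of points in a union of $k$ chains of cells. Clearly $\Lambda\le\Lambda'$.

For the converse, we take the chains to be disjoint, and list the points of each chain in the order of their cells. Delete each point whose cell shares a row or a column with the cell of the next point. What remains of each chain is an increasing sequence. Put $K=\varepsilon^{-3/2}$. In expectation, the whole process has at most $CN^2\varepsilon^4K$ pairs of points that share a row or a column and are within $K$ cells of each other. Each chain has at most $2N/K$ consecutive pairs that are further apart. Hence
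\begin{equation}\label{discretise}
\E|\Lambda'-\Lambda|\le CN^2\varepsilon^4K+2kN/K\le C\sqrt\varepsilon\,n .
\end{equation}

The cell counts are independent Poisson variables with means at most $C\varepsilon^2$. A Poisson and a geometric variable with the same mean $m\le1$ can be coupled with expected difference $O(m^2)$. Replacing the counts by geometric variables thus changes $\Lambda'$ by at most $C\varepsilon^2n$ in expectation. The resulting array satisfies \eqref{assumption} with $\m=\varepsilon^2\rho$, and $k/N\to\varepsilon r$. We apply Theorem~\ref{Thm_main} (B) and substitute $g=\varepsilon h$. For the geometric array, this shows that $\Lambda'/n$ converges in probability to
\begin{equation}\label{eps problem}
\max_h\iint_Q\varepsilon^{-2}\sigma_{\varepsilon^2\rho}(\varepsilon s,\varepsilon t)\,dx\,dy ,
\end{equation}
where $h$ is as in \eqref{perm formula}, with the additional constraint $s+t\le1/\varepsilon$.

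By \eqref{def sigma} and the bound $\sqrt{(1-\varepsilon s)(1-\varepsilon t)}\ge1-\varepsilon(s+t)$, we have
\[
0\le\varepsilon^{-2}\sigma_{\varepsilon^2\rho}(\varepsilon s,\varepsilon t)-\Phi_\rho(s,t)\le C\varepsilon(s+t).
\]
Also $\iint_Q(s+t)\le2r$, and each Lipschitz function $h$ satisfies the additional constraint for small $\varepsilon$. So \eqref{eps problem} tends to the right-hand side of \eqref{perm formula} as $\varepsilon\to0$. Together with \eqref{discretise}, this proves (A). \qed

\subsection{Proof of Theorem~\ref{Thm_perm} (B)}

Here $\rho=1/2$ on a diamond of area $2$, and $\Phi_0=0$ outside it. With $\mathsf x=y-x\in(-1,1)$, we have $\sqrt{st}\le(s+t)/2=\partial_{\mathsf x}h$. The average of $\partial_{\mathsf x}h$ over the diamond is at most $r/2$. The function $\upsilon\mapsto\rho-(\sqrt\rho-\upsilon)_+^2$ is concave and non-decreasing. By Jensen's inequality, the integral in \eqref{perm formula} is therefore at most
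\[
1-\big(1-r/\sqrt2\big)_+^2 .
\]
Equality holds for $h=r(1+y-x)/2$, truncated to $[0,r]$. The derivative of this expression in $r$ is $(\sqrt2-r)_+$. Since $\nu_i$ is non-increasing, (B) follows from (A). \qed

\appendix
\section{Proof of Lemma~\ref{Lem_tableau}}\label{App}

We show that
\begin{equation}\label{omega expansion}
\begin{aligned}
\omega_i&=\sum_{j=0}^{k'-1}\frac{Y_{i+1,j}}{Y_{i,j}}\quad(1\le i<k),&\qquad\omega_k&=\frac1{Y_{k,0}},\\
\omega_{k+j}&=\sum_{i=1}^k\frac{Y_{i,j-1}}{Y_{i,j}}\quad(1\le j<k'),&\omega_n&=\frac{Y_{1,k'-1}}z .
\end{aligned}
\end{equation}
All terms are positive. Their degrees are at most zero exactly when the inequalities defining $\cT$ hold, so \eqref{omega expansion} proves the lemma.

The formulas for $\omega_k$ and $\omega_n=\omega_0$ follow from the definitions and \eqref{cyclic}. For the others, we use the three-term Pl\"ucker relation
\[
[K,e_1,e_3][K,e_2,e_4]=[K,e_1,e_2][K,e_3,e_4]+[K,e_1,e_4][K,e_2,e_3],
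\]
where $e_1<e_2<e_3<e_4$, $|K|=k-2$, and each bracket is written in increasing order.

Fix $1\le j<k'$, and put
\[
\varrho_i=\frac{[i-k+1,\dots,0,\;j,\;j+2,\dots,j+i]}{[i-k+1,\dots,0,\;j+1,\dots,j+i]} .
\]
Then $\varrho_1=Y_{1,j-1}/Y_{1,j}$ and $\varrho_k=\omega_{k+j}$. For $2\le i\le k$, take $K=\{i-k+1,\dots,0\}\cup\{j+2,\dots,j+i-1\}$ and the indices $i-k<j<j+1<j+i$. The relation gives
\[
\varrho_i-\varrho_{i-1}=\frac{P_{i-1,j+1}P_{i,j-1}}{P_{i-1,j}P_{i,j}}=\frac{Y_{i,j-1}}{Y_{i,j}} .
\]
Summing over $i$ yields the formula for $\omega_{k+j}$.

Next, fix $1\le i<k$, and put
\[
\tilde\varrho_j=\frac{[i-k,\;i-k+2,\dots,0,\;j+1,\dots,j+i]}{[i-k+1,\dots,0,\;j+1,\dots,j+i]} .
\]
Then $\tilde\varrho_0=\omega_i$, and $\tilde\varrho_{k'}=0$ because $k'+i=(i-k)+n$. Take $K=\{i-k+2,\dots,0\}\cup\{j+2,\dots,j+i\}$ and the indices $i-k<i-k+1<j+1<j+i+1$. The relation gives
\[
\tilde\varrho_j-\tilde\varrho_{j+1}=\frac{P_{i-1,j+1}P_{i+1,j}}{P_{i,j}P_{i,j+1}}=\frac{Y_{i+1,j}}{Y_{i,j}} .
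\]
Summing over $0\le j<k'$ yields the formula for $\omega_i$. \qed

\end{document}
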